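\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bw}{\overline{w}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Almost Linear Time Solvers]{Almost Linear Time Solvers for Convex Envelopes and the Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Oliker--Prussner discretization of the Monge-Amp\`ere obstacle problem, to accuracy $\ve$ in the max norm, in expected time $N^{1+o(1)}\log^{O(1)}(1/\ve)$. This holds for arbitrary sets of $N$ nodes in the plane and for Cartesian grids in any dimension, with data of polynomial size. No regularity, nondegeneracy or initial guess is needed. The same method solves semi-discrete optimal transport with quadratic cost, and discrete optimal transport exactly, in almost linear time. The convex envelope of a grid function is computed exactly in $O(N\log N)$ expected operations. The main tool is a graph of nearly linear size whose distances approximate the gaps between a convex function and its supporting planes.
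\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded convex domain, $f:\overline\Omega\to\R$ an obstacle and $\mu$ a nonnegative measure on $\Omega$. We are concerned with the cost of computing the largest convex function $u\le f$ whose Monge-Amp\`ere measure dominates $\mu$. Formally, $u$ solves
\begin{equation}\label{E:pde}
\min\big\{f-u,\ \det D^2u-\mu\big\}=0\quad\text{in }\Omega .
\end{equation}
For $\mu=0$ this is the convex envelope of $f$. If the obstacle is touched only on $\partial\Omega$, then \eqref{E:pde} is the Dirichlet problem for the Monge-Amp\`ere equation. If the range of $\nabla u$ is prescribed instead, we obtain optimal transport with quadratic cost.

The accuracy of monotone discretizations of these problems is better understood than the cost of solving them. For convex envelopes, Oberman \cite{Ob1,Ob2} introduced an obstacle formulation and a wide stencil scheme. Li and Nochetto \cite{LN} adapted the two-scale method of \cite{NNZ} and proved the rate $O(h^{(k+\alpha)^2/(2+k+\alpha)})$ for $u,f\in C^{k,\alpha}$. They solve the discrete equations with Howard's algorithm, note that its iteration count is not known in advance, and leave open the efficient solution of its linear systems. Their paper is our starting point.

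There are also direct methods for the envelope of $N$ nodal values. Two fast Legendre transforms \cite{Lu} take linear time, but the grid of slopes causes an error of order $h$ in general. The bounds for general convex hull algorithms \cite{Chaz,Chan} exceed $N$ by a power of $N$ when $d\ge3$. Approximate hulls can be computed with an arbitrarily small loss in the exponent \cite{AFM}.

For $\mu\ne0$ the classical scheme is due to Oliker and Prussner \cite{OP}, and its pointwise convergence rates are studied in \cite{NZ}. Its counterpart in optimal transport is the semi-discrete problem \cite{AHA,Me}. Damped Newton's method converges globally for the latter \cite{KMT}, but the proven rate deteriorates with $N$. The scaling method of \cite{ARSY} takes time $N^{O(d)}\log(1/\ve)$. Transport between two grids reduces to a flow problem with $O(N^{1+1/d})$ arcs \cite{ABGV}, and sparse multiscale solvers such as \cite{Sch} are fast in experiments but have no comparable bound. For matching points in the plane with squared distances, scaling takes about $N^{3/2}$ operations \cite{GT,SA}, and a $(1+\ve)$-approximation about $N^{5/4}$ \cite{LR}.

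We show that all these problems can be solved in almost linear time. The nodes may be arbitrary in the plane, or lie on a Cartesian grid in any dimension.
\begin{enumerate}[(i)]
\item The discrete convex envelope is computed exactly in $O(N\log N)$ expected operations (Theorem \ref{T:hull}). On a cube its error is $O(h^{k+\alpha})$ for $f\in C^{k,\alpha}$, $k=0,1$, which is optimal.
\item The Oliker--Prussner discretization of \eqref{E:pde} is solved to max norm accuracy $\ve$ in expected time $N^{1+o(1)}\log^{O(1)}(U/\ve)$, where $U$ bounds the data (Theorem \ref{T:MA}).
\item The same bound holds for semi-discrete transport from a box. An \emph{exact} optimal plan between the nodes and $M$ arbitrary points is found in expected time $(N+M)^{1+o(1)}\log^{O(1)}U$ (Corollaries \ref{C:semi} and \ref{C:exact}).
\end{enumerate}
To our knowledge, no almost linear bound was known for (ii) or (iii) when $d\ge2$, or for (i) when $d\ge3$.

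The new ingredient is Theorem \ref{T:graph}. It encodes the gaps between a convex nodal function and its supporting planes, up to a factor $2$ and a tiny additive error, as distances in a sparse directed graph. One minimum cost flow in this graph removes a quarter of the energy error. We use the almost linear flow algorithm of \cite{CKL,vdB} as a black box. The graph is a net in the Hilbert geometry of a polyhedral cone. Such nets appear in convex approximation \cite{AFM,AM}, and the relation between Hilbert volume and flags appears in \cite{VW}. Repeatedly solving a coarse problem for the reduced costs is the idea behind cost scaling \cite{GT}, the method of \cite{ARSY}, and boosting for transshipment \cite{Zu}.

Section \ref{S:env} defines the discrete problem and treats convex envelopes. Section \ref{S:graph} constructs the graph. Section \ref{S:cost} describes the solver and proves the complexity bounds. Section \ref{S:OT} applies it to optimal transport and discusses its limitations.

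\section{Discrete Convex Envelopes}\label{S:env}

Throughout, $d$ is fixed, and the constants $C$ and those in $O(\cdot)$ depend only on $d$. Time is measured on a random access machine with words of logarithmic length. The algorithms are randomized, but their output is always correct.

\subsection{Definition of the Discrete Problem}
We scale the nodes to have integer coordinates. Let $B=[0,n]^d$ and let $X\subset\Z^d$ be a set of nodes in the interior of $B$. We consider two settings:
\begin{enumerate}[(A)]
\item $d=2$ and $N:=\#X$;
\item $d$ is arbitrary and $N:=(n+1)^d$.
\end{enumerate}
Setting (A) covers every planar mesh with rational vertices, since $n$ will enter only through $\log n$. Setting (B) covers the points of a Cartesian grid in a given domain. The integer $U\ge n$ will bound all data.

For a function $\vp$ on a finite set, let $\Gamma\vp$ be its convex envelope and let
\[
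\vp^*(y):=\max_z\big(z\cdot y-\vp(z)\big),\qquad
\partial\vp(x):=\{y\in\R^d:\ \vp^*(y)=x\cdot y-\vp(x)\}.
\]
Suppose that $\Omega_h:=\conv X$ has nonempty interior. Let $f:X\to\R$, and let $\mu_x\ge0$ be masses with $\mu_x=0$ for $x\in\partial\Omega_h$. The discrete version of \eqref{E:pde} asks for $u_h:X\to\R$ such that
\begin{equation}\label{E:disc}
u_h(x)=\Gamma u_h(x),\qquad
\min\big\{f(x)-u_h(x),\ |\partial u_h(x)|-\mu_x\big\}=0
\qquad\forall\,x\in X .
\end{equation}
At an extreme point of $\Omega_h$ we have $|\partial u_h(x)|=\infty$, so $u_h(x)=f(x)$. If $\mu=0$, then $\Gamma f$ solves \eqref{E:disc}. If the interior values of $f$ exceed its boundary values, then \eqref{E:disc} is the Oliker--Prussner scheme for the Dirichlet problem.

\begin{Lemma}[existence]\label{L:exist}
If $|f|\le U$ and $0\le\mu_x\le U$, then \eqref{E:disc} has a solution for which all affine pieces of $\Gamma u_h$ have gradients of size at most $CU^{d+2}$.
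\end{Lemma}

\begin{proof}
Consider the functions $v\le f$ with $v=\Gamma v$ on $X$ and $|\partial v(x)|\ge\mu_x$ for all $x$. One of them is $v_0(x)=dU(|x|^2-dn^2)-U$. Indeed, distinct nodes are at distance at least $1$, so $\partial v_0(x)$ contains a ball of radius $dU$.

This family is closed under maxima, because $\partial v(x)\subset\partial\max(v,v')(x)$ when $v(x)\ge v'(x)$. It is closed under limits, because $|\partial v(x)|$ depends continuously on $v$ at interior nodes. It therefore has a largest element $u_h$. Suppose that $u_h(x)<f(x)$ and $|\partial u_h(x)|>\mu_x$. Raising $u_h(x)$ slightly preserves both inequalities and enlarges the other subdifferentials, which contradicts maximality. Hence $u_h$ solves \eqref{E:disc}.

Finally, $v_0\le u_h\le f$ gives $|u_h|\le CU^3$. The gradient bound follows from Cramer's rule, since the nodes are integer points.
\end{proof}

Uniqueness will be proved in Theorem \ref{T:MA}.

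\subsection{Exact Computation of the Envelope}
Let $Z$ be the union of $X$ and the vertices of $B$, and let $\vp:Z\to\R$. Number the points of $Z$ and replace $\vp(z_i)$ by $\vp(z_i)+\tau^i$, with $\tau>0$ infinitesimal. The lower convex hull of the perturbed data projects to a triangulation $\mT$ of $B$. On each $\sigma\in\mT$, the function $\Gamma\vp$ is the affine interpolant $\ell_\sigma$ of $\vp$. Comparisons of perturbed values cost $O(1)$ operations \cite{EM}.

\begin{Theorem}[exact envelope]\label{T:hull}
The triangulation $\mT$ has $O(N)$ simplices. In $O(N\log N)$ expected arithmetic operations one can compute $\mT$ and, for every $z\in Z$, a simplex of $\mT$ containing $z$. In setting {\rm(B)}, $Z$ may be any subset of $B\cap\Z^d$ containing the vertices of $B$, and a simplex is found for every point of $B\cap\Z^d$.
\end{Theorem}

\begin{proof}
Setting (A) is classical: it asks for a convex hull in $\R^3$ and planar point location \cite{Ed}. In setting (B) we use random incremental construction \cite{CS}, and charge its cost to volume.

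\textbf{Step 1 - Lattice points of a simplex.}
Let $\sigma$ have vertices $v_0,\dots,v_d\in\Z^d$, and let $Q$ be the matrix with columns $v_i-v_0$. Then $V(\sigma):=d!\,|\sigma|=|\det Q|$ is a positive integer. Every triangulation of $B$ with integer vertices satisfies
\begin{equation}\label{E:vol}
\sum_\sigma V(\sigma)=d!\,n^d,
\end{equation}
so it has $O(N)$ simplices.

The parallelepiped $v_0+Q[0,1)^d$ contains exactly $V(\sigma)$ lattice points. All of them are reached from $v_0$ by repeatedly adding a unit coordinate vector and reducing modulo $Q\Z^d$. They include every lattice point of $\sigma$ except $v_1,\dots,v_d$. With a hash table, we can thus list $\sigma\cap\Z^d$ in $O(V(\sigma))$ expected operations.

\textbf{Step 2 - Insertion.}
We start with the vertices of $B$ and insert the other points of $Z$ in random order, using the perturbed values. We maintain the current triangulation, its adjacencies, and a pointer from each lattice point of $B$ to a simplex containing it.

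To insert $z$, we remove the simplices with $\ell_\sigma(z)>\vp(z)$. The current envelope is $\max_\sigma\ell_\sigma$. Hence, if any simplex is removed, the one to which $z$ points is removed. The removed simplices are the facets of a convex polyhedron visible from a point. They are therefore connected through $(d-1)$-faces, and a graph search finds them.

The new simplices join $z$ to those $(d-1)$-faces on the boundary of the removed region whose hyperplanes do not contain $z$. This is the beneath-beyond step \cite{Ed}. We update the adjacencies by hashing the $(d-1)$-faces, and reset the pointers of all lattice points in the new simplices by Step 1. A simplex is removed at most once. The total expected cost is therefore bounded by a constant times $N+\sum V(\sigma)$, where the sum runs over all simplices ever created.

\textbf{Step 3 - Expected cost.}
Condition on the set of the first $i$ inserted points, which determines the $i$-th triangulation. A simplex of this triangulation is new only if the last point is one of its vertices. This has probability at most $(d+1)/i$. By \eqref{E:vol}, the expectation of $\sum V(\sigma)$ is at most
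\[
d!\,n^d\Big(1+\sum_{i\le N}\frac{d+1}{i}\Big)=O(N\log N).\qedhere
\]
\end{proof}

\begin{Corollary}[optimal accuracy]\label{C:rate}
Let $f\in C^{k,\alpha}([0,1]^d)$ with $k=0,1$ and $0<\alpha\le1$, and let $u$ be its convex envelope. The envelope $u_h$ of the values of $f$ on the grid of size $h=1/n$ is computed in $O(N\log N)$ expected operations, and
\[
\|u-u_h\|_{L^\infty}\le Ch^{k+\alpha}|f|_{C^{k,\alpha}} .
\]
Every deterministic method that uses $N$ values of $f$ has worst case error at least $cN^{-(k+\alpha)/d}$ on the class $|f|_{C^{k,\alpha}}\le1$, with $c=c(d)>0$.
\end{Corollary}

\begin{proof}
The function $u_h$ is the convex envelope of the piecewise linear interpolant $\mathcal I_hf$ on a uniform triangulation of the grid. Taking envelopes does not increase distances in the max norm, so $\|u-u_h\|_{L^\infty}\le\|f-\mathcal I_hf\|_{L^\infty}$. For the lower bound, run the method on $f=0$. Some cube of side $cN^{-1/d}$ contains no sample. The method cannot distinguish $0$ from a negative bump of depth $cN^{-(k+\alpha)/d}$ supported in that cube.
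\end{proof}

\subsection{Evaluation of the Legendre Transform}
We shall need $\vp^*$ at many slopes that are not known in advance.

\begin{Lemma}[slope queries]\label{L:query}
Let $\vp:Z\to\mathbb Q$. After the computation in Theorem \ref{T:hull}, and $O(N\log N)$ further operations, a maximizer of $z\cdot y-\vp(z)$ over $Z$ can be found for any $y\in\mathbb Q^d$. The time per query is polynomial in $\log(NU)$ and in the bit sizes of $y$ and of the values of $\vp$.
\end{Lemma}

\begin{proof}
In setting (A) this is an extreme point query for a polytope in $\R^3$ \cite{Ed}. In setting (B), let $g(x)=\Gamma\vp(x)-y\cdot x$. The pointers give the value and a subgradient of $g$ at every lattice point of $B$. It suffices to minimize $g$ over these points, because the best vertex of the simplex containing a minimizer solves the query. We follow Lenstra's method \cite{Le}, taking care to evaluate $g$ only at lattice points.

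The lattice width of a polytope $P$ is the minimum of $\max_{x,x'\in P}a\cdot(x-x')$ over $a\in\Z^d\setminus\{0\}$. By the flatness theorem \cite{Bar}, there is $\omega=\omega(d)$ such that every convex body of lattice width greater than $\omega$ contains a lattice point. In fixed dimension, mixed integer linear programs are solvable in polynomial time \cite{Le}. So we can compute the lattice width, a direction attaining it, and a lattice point of $P$ if there is one.

Start with $P=B$. Suppose that $P$ has lattice width greater than $2\omega$, and let $c$ be its centroid. Every translate of $P/2$ contains a lattice point, so $|P|\ge1$. Choose a lattice point $z=(c+x_0)/2$ with $x_0\in P$, record $g(z)$, and let $p\in\partial g(z)$. If $p=0$ we are done. Otherwise replace $P$ by $P\cap\{x:p\cdot(x-z)\le0\}$, which loses no point better than $z$.

The set $(P+x_0)/2\subset P$ has centroid $z$. By Gr\"unbaum's theorem \cite{Gr}, each half-space bounded by a hyperplane through $z$ contains at least a third of its volume. The cut thus removes at least $2^{-d}|P|/3$.

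After $O(\log n)$ cuts the lattice width is at most $2\omega$. The lattice points of $P$ then lie in at most $2\omega+1$ parallel lattice hyperplanes. We repeat the procedure in each of them, in lattice coordinates. The recursion has depth at most $d$, so bit sizes and running time remain polynomial.
\end{proof}

\section{Multiscale Graph}\label{S:graph}

Fix $L\ge\log_2(NU)$. We call a rational number or vector \emph{short} if it has $L^{O(1)}$ bits. In this section $\vp:Z\to\mathbb Q$ has values of $O(L)$ bits, and
\[
D(z,y):=\vp(z)+\vp^*(y)-z\cdot y\ge0
\]
is the gap at $z$ between $\vp$ and its supporting plane of slope $y$. We assume that $\vp$ is strictly convex in the following sense: for each $x\in X$ there is a slope $y_x$ with
\begin{equation}\label{E:strict}
|y_x|\le2^{O(L)},\qquad D(x,y_x)=0,\qquad D(z,y_x)\ge2^{-O(L)}\quad\forall\,z\in Z\setminus\{x\}.
\end{equation}

\subsection{The Cone of Gap Functions}
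Let $r=d+2$. We regard $w=(s,y,t)\in\R\times\R^d\times\R=\R^r$ as a function on $Z\cup\{\infty\}$, namely
\[
w(z):=s\vp(z)-y\cdot z+t,\qquad w(\infty):=s.
\]
Let $\mK$ be the cone of those $w$ that are nonnegative on $Z\cup\{\infty\}$, and write $w\le w'$ if $w'-w\in\mK$. The gap $D(\cdot,y)$ is the element $(1,y,\vp^*(y))$ of $\mK$.

Let $\lambda(w)$ be the sum of $w(\infty)$ and the values of $w$ at the vertices of $B$. Let $\bw:=(1,0,3\|\vp\|_\infty+1)$, an interior point of $\mK$. The affine function $t-y\cdot z$ attains its maximum over $B$ at a vertex. Hence $w(z)\le(2\|\vp\|_\infty+1)\lambda(w)$ for $w\in\mK$, and
\begin{equation}\label{E:dom}
w\le\lambda(w)\,\bw\qquad\forall\,w\in\mK .
\end{equation}
In particular, $P:=\{w\in\mK:\lambda(w)=1\}$ is a polytope of dimension $r-1$.

For short $w$ we can decide in time $L^{O(1)}$ whether $w\in\mK$, and otherwise find $z$ with $w(z)<0$. For $s>0$ this is Lemma \ref{L:query} (slope queries). For $s=0$ it suffices to check the vertices of $B$, and for $s<0$ we take $z=\infty$.

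We now recall a consequence of the ellipsoid method \cite[Chapter 6]{GLS}. Suppose that a polytope is defined by inequalities of bounded bit size and is given by a separation oracle. Then a linear function can be optimized over it exactly, with a number of operations and oracle calls polynomial in the dimension and these bit sizes. The number of inequalities is irrelevant. Consequently, each linear program in this section is solved in time $L^{O(1)}$.

\begin{Lemma}[chains of faces]\label{L:chains}
The polytope $P$ has $O(N)$ chains of faces.
\end{Lemma}

\begin{proof}
The dual cone of $\mK$ is generated by the vectors $(\vp(z),-z,1)$, $z\in Z$, and $(1,0,0)$. Up to a linear change of variables, it is the cone over the epigraph of $\Gamma\vp$. It is triangulated by the $\#\mT$ simplicial cones generated by $(1,0,0)$ and the vectors of the vertices of one $\sigma\in\mT$.

Let $G_1\subset\dots\subset G_r$ be a complete flag of faces of the dual cone. The triangulation restricts to each $G_i$. By induction on $i$, we can choose cones $\sigma_1\subset\dots\subset\sigma_r$ of the triangulation with $\sigma_i\subset G_i$ and $\dim\sigma_i=i$. These cones determine the flag, so there are at most $r!\,\#\mT$ complete flags. Every chain is part of a complete flag, and duality reverses chains. Theorem \ref{T:hull} (exact envelope) finishes the proof.
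\end{proof}

\subsection{Rounding and Covering}
Let $\theta\le1/8$ be the reciprocal of an integer of size $O(L)$. We first round the elements of $\mK$ upwards to a small set.

\begin{Lemma}[rounding]\label{L:round}
Let $\mathcal W=\{w:\ 2^{-K}\bw\le w\le2^K\bw\}$ with $K=O(L)$. There is a set of $NL^{O(1)}$ short vectors with the following property. Given a short $w\in\mathcal W$, one finds in time $L^{O(1)}$ an element $\rho(w)$ of this set such that
\[
w\le\rho(w)\le(1+2\theta)w .
\]
\end{Lemma}

\begin{proof}
For a face $G$ of $P$, let $v(G)$ be its lexicographically smallest vertex. We decompose $p=w/\lambda(w)$, starting with $G=P$.

Compute $v=v(G)$ by linear programming, and stop if $p=v$. Otherwise follow the ray from $v$ through $p$ to its last point $p'$ in $P$. Find $z\in Z\cup\{\infty\}$ with $p'(z)=0<v(z)$ by calling the separation oracle just beyond $p'$. A step of size $2^{-L^{O(1)}}$ is small enough, because the ray crosses each constraint at a short parameter value. Then $p\in[v,p']$, and $p'$ lies in the proper face $G'=\{q\in G:q(z)=0\}$. Continue with $p'$ and $G'$.

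After at most $r$ rounds we have
\[
w=\sum_ic_i\,v(G_i),\qquad 0\le c_i\le\lambda(w)\le2^{O(L)},
\]
for a chain $G_1\supsetneq G_2\supsetneq\cdots$ of faces. Put $\eta=\theta2^{-K}/r$. Let $c_i'$ be the smallest number of the form $\eta(1+\theta)^l$, $l=0,1,\dots$, with $c_i'\ge c_i$. Define $\rho(w)=\sum_ic_i'v(G_i)$. Since $v(G_i)\le\bw$ by \eqref{E:dom},
\[
w\le\rho(w)\le(1+\theta)w+r\eta\,\bw\le(1+2\theta)w .
\]
There are $O(N)$ chains by Lemma \ref{L:chains}, and $O(L^2)$ possible values of each $c_i'$. All these values and all vertices of $P$ are short.
\end{proof}

Next we cover the vectors between $w$ and $2w$. The size of this cover does not depend on $N$. The basis in the proof is a crude barycentric spanner in the sense of \cite{AK}.

\begin{Lemma}[covering]\label{L:cover}
Let $w$ be a short interior point of $\mK$. In time $L^{O(1)}$ one finds a set $\mN(w)$ of $O(\theta^{-r})$ short vectors $v'$ with $w\le v'\le3w$ and the following property. If $w\le v\le2w$, then some $v'\in\mN(w)$ satisfies $v\le v'\le v+\theta w$.
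\end{Lemma}

\begin{proof}
The set $H=\{v:-w\le v\le w\}$ is a symmetric polytope with nonempty interior. For $i=1,\dots,r$, choose a nonzero linear form $g_i$ that vanishes at $v_1,\dots,v_{i-1}$, and let $v_i$ maximize $g_i$ on $H$. The vectors $v_i$ form a basis. If $\sum_lc_lv_l\in H$, then $\sum_{l\le i}c_lv_l\in(1+\sum_{l>i}|c_l|)H$. Applying $g_i$ gives $|c_i|\le1+\sum_{l>i}|c_l|$, whence $|c_i|\le2^{r-i}$.

Let $\mN(w)$ consist of the vectors
\[
v'=(1+\theta/2)w+\sum_ic_i'v_i,\qquad c_i'\in(\theta/r)\Z\cap[-2^r,2^r],
\]
that satisfy $w\le v'\le3w$. If $w\le v\le2w$, write $v-w=\sum_ic_iv_i\in H$ and round each $c_i$ to the nearest $c_i'$. The rounding error lies in $(\theta/2)H$, so $v\le v'\le v+\theta w\le3w$.
\end{proof}

\subsection{Construction of the Graph}
We can now represent the matrix $(w_j(x))$, which has $M'\cdot\#X$ entries, by a graph of nearly linear size.

\begin{Theorem}[sparse graph]\label{T:graph}
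Assume \eqref{E:strict}. Let $w_1,\dots,w_{M'}\in\mK$ be short and satisfy $2^{-O(L)}\bw\le w_j\le2^{O(L)}\bw$. In expected time $(N+M')L^{O(1)}$ one can construct a directed graph, whose vertices include the indices $j$ and the nodes $x\in X$, such that
\begin{equation}\label{E:dist}
w_j(x)\le\dist(j,x)\le2w_j(x)\qquad\forall\,j,\ \forall\,x\in X .
\end{equation}
Every path has $O(L)$ arcs, and no arc leaves $X$. The arcs entering $X$ have short lengths in $[0,2^{O(L)}]$, and all other arcs have length zero.
\end{Theorem}

\begin{proof}
\textbf{Step 1 - Parameters.}
For $x\in X$ let $q_x=D(\cdot,y_x)\in\mK$. By \eqref{E:strict} and \eqref{E:dom}, there is $t_0=2^{-O(L)}$ such that $t_0q_x\le w_j$ for all $x$ and $j$. By \eqref{E:strict} we can then choose a positive integer $S=O(L)$ such that
\begin{equation}\label{E:S}
2^St_0\,q_x(z)>2w_j(x)\qquad\forall\,j,\ \forall\,x\in X,\ \forall\,z\in Z\setminus\{x\}.
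\end{equation}
Put $\theta=1/(8S)$.

\textbf{Step 2 - Definition and size.}
The graph has layers $0,\dots,S$, followed by $X$. Layer $0$ consists of the vectors $w_j$, which we identify with their indices. For each $w$ in a layer $i<S$ and each $v'\in\mN(w)$, we place $w'=\rho(v')$ in layer $i+1$ and add an arc $w\to w'$ of length zero. Equal vectors within a layer $i\ge1$ are identified, using a search tree. For $w$ in layer $S$, we find a minimizer $x$ of $w$ on $Z$ by Lemma \ref{L:query}. If $x\in X$, we add an arc $w\to x$ of length $w(x)$.

Every arc between layers satisfies $w\le w'\le3(1+2\theta)w\le4w$. Since $4^S=2^{O(L)}$, Lemma \ref{L:round} (rounding) applies in all layers with one value of $K$. Thus each of the layers $1,\dots,S$ has $NL^{O(1)}$ vertices, all of them short. The arcs leaving a vertex are computed in time $L^{O(1)}$. This proves the bound on the time.

\textbf{Step 3 - Distances.}
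The vectors increase along every path, which gives the lower bound in \eqref{E:dist}. For the upper bound, fix $j$ and $x$. We construct a path $w^0=w_j,w^1,\dots,w^S$ with
\begin{equation}\label{E:path}
w^i\ge2^it_0\,q_x,\qquad w^i(x)\le(1+2\theta)^{2i}\,w_j(x).
\end{equation}
This holds for $i=0$. Given $w^i$, let
\[
v=w^i+2^it_0\,q_x .
\]
Then $w^i\le v\le2w^i$ and $v\ge2^{i+1}t_0q_x$. Moreover $v(x)=w^i(x)$, because $q_x(x)=0$. Lemma \ref{L:cover} (covering) provides $v'\in\mN(w^i)$ with $v\le v'\le v+\theta w^i$. The successor $w^{i+1}=\rho(v')$ satisfies
\[
w^{i+1}\ge v,\qquad w^{i+1}(x)\le(1+2\theta)(1+\theta)\,w^i(x),
\]
which proves \eqref{E:path}.

Since $(1+2\theta)^{2S}\le\exp(1/2)<2$, we have $w^S(x)\le2w_j(x)$. By \eqref{E:S} and \eqref{E:path}, $x$ is the unique minimizer of $w^S$ on $Z$. Hence the arc $w^S\to x$ is present, and its length is at most $2w_j(x)$.
\end{proof}

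\begin{remark}[role of the geometry]
The nodes enter only through the bound $\#\mT=O(N)$ and the slope queries. The subdifferentials of $\vp$ may be arbitrarily long and thin. This is why the solver needs no regularity of the solution or of the iterates.
\end{remark}

\section{Complexity Estimates}\label{S:cost}

\subsection{Variational Formulation}
Let $\nu$ be a measure on the space of slopes, of one of two types:
\begin{enumerate}[(a)]
\item Lebesgue measure on a box $Y\subset[-U,U]^d$ with integer vertices; here we set $M=0$;
\item a sum of $M$ point masses at integer points of $[-U,U]^d$, with positive integer weights of total at most $U$.
\end{enumerate}
Its total mass satisfies $1\le|\nu|\le(2U)^d$. Let $|f|\le U$, $\mu_x\ge0$ and $\sum_x\mu_x\le|\nu|$. The numbers $f(x)$ and $\mu_x$ may be real, as only their leading binary digits will be read. Boundary nodes may now carry mass. We consider the convex problem
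\begin{equation}\label{E:J}
\text{minimize}\quad J(\vp):=\int\vp^*\,d\nu+\sum_{x\in X}\mu_x\vp(x)
\quad\text{over }\vp:X\to\R,\ \vp\le f .
\end{equation}
Without the obstacle, this is the Kantorovich functional of \cite{AHA}.

\begin{Lemma}[bounded minimizer]\label{L:min}
Problem \eqref{E:J} has a minimizer $u$ with $f-u\le A:=2U+dU^2$.
\end{Lemma}

\begin{proof}
Given $\vp\le f$, let $\widetilde\vp(x)=\max\{x\cdot y-\vp^*(y):y\in[-U,U]^d\}$. Then $\widetilde\vp\le\vp$ and $\widetilde\vp^*=\vp^*$ on $[-U,U]^d$, so $J(\widetilde\vp)\le J(\vp)$. Adding a nonnegative constant does not increase $J$, because $\sum_x\mu_x\le|\nu|$. We may thus raise $\widetilde\vp$ until it touches $f$. Its oscillation is at most $dU^2$, so $f-\widetilde\vp\le A$. The claim follows by compactness.
\end{proof}

\subsection{Lumping of Slopes}
The next lemma reduces both types of measure to the finite input of Theorem \ref{T:graph}.

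\begin{Lemma}[lumping]\label{L:lump}
Let $\vp:Z\to\mathbb Q$ be as in Section \ref{S:graph}, and suppose that for $y\in[-U,U]^d$ the maximum defining $\vp^*(y)$ is attained only in $X$. Let $2^{-O(L)}\le\delta\le1$. There is a partition of $\R^d$, up to $\nu$-null sets, into $M'=(N+M)L^{O(1)}$ sets $Y_j$, and there are vectors $w_j$ as in Theorem \ref{T:graph}, such that
\[
D(x,y)\le w_j(x)\le2D(x,y)+\delta\qquad\forall\,x\in X,\ \forall\,y\in Y_j .
\]
The vectors $w_j$ and masses $\nu_j=\nu(Y_j)$ are computed in expected time $(N+M)L^{O(1)}$.
\end{Lemma}

\begin{proof}
Choose $\eta=2^{-O(L)}$ with $\eta\bw\le\delta/2$ on $Z$. For type (b), take one set $Y_j=\{y_j\}$ for each atom, and $w_j=D(\cdot,y_j)+\eta\bw$.

For type (a), the box $Y$ is covered by the polytopes $\partial\vp(x)$, $x\in X$, which have disjoint interiors. They are bounded because $X$ lies in the interior of $B$. By \eqref{E:strict}, each $x\in X$ is a vertex of $\mT$. For every face $F$ of $\mT$, choose a simplex $\sigma\in\mT$ containing it and set $p_F=\nabla\ell_\sigma$. To each chain $\{x\}=F_0\subsetneq\dots\subsetneq F_d$ with $x\in X$ we associate
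\[
\Delta=\conv(p_{F_0},\dots,p_{F_d})\subset\partial\vp(x).
\]

These $O(N)$ simplices tile the polytopes $\partial\vp(x)$ up to null sets. Indeed, for the perturbed values that define $\mT$, the faces of $\partial\vp(x)$ are dual to the faces $F\ni x$, and $p_F$ lies in the face dual to $F$. The claim then follows by coning each face from its chosen point over its own facets. It persists as $\tau\to0$, since the indicator functions of all these polytopes converge in $L^1$. We discard the degenerate simplices.

Let $p_0,\dots,p_d$ be the vertices of $\Delta$, which have size $2^{O(L)}$, and let $\beta_i(y)$ be the barycentric coordinates. Since $\vp^*$ is affine on $\Delta$,
\[
D(x,y)=\sum_i\beta_i(y)\,D(x,p_i)\qquad\forall\,y\in\Delta .
\]
Choose $I=O(L)$ so that $(d+1)2^{-I}D(x,p_i)\le\delta/2$ for all $x$, $i$ and $\Delta$. For $k\in\{0,\dots,I\}^{d+1}$, let $Y_{\Delta,k}$ be the set of $y\in\Delta\cap Y$ with $2^{-k_i-1}<\beta_i(y)\le2^{-k_i}$ for all $i$. We omit the lower bound when $k_i=I$. On this set, $\beta_i\le2^{-k_i}\le2\beta_i+2^{-I}$. Therefore
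\[
w_{\Delta,k}=\sum_i2^{-k_i}D(\cdot,p_i)+\eta\bw
\]
has the required properties. Each $Y_{\Delta,k}$ is defined by $O(1)$ short inequalities, so its volume is computed exactly in time $L^{O(1)}$.
\end{proof}

\subsection{The Solver}
We use the following result. In a directed graph with $m$ arcs, and with integer demands, capacities and costs bounded by $W$, an integral minimum cost flow can be computed in time $m^{1+o(1)}\log^{O(1)}W$ \cite{CKL,vdB}. Optimal dual variables are given by shortest distances in the residual graph, which are computed in expected time $m\log^{O(1)}(mW)$ \cite{BNW}. Uncapacitated problems with nonnegative costs are included, by taking large capacities.

\begin{Theorem}[almost linear complexity]\label{T:main}
Let $0<\ve\le1$ and $L=\log_2((N+M)U/\ve)$. In settings {\rm(A)} and {\rm(B)}, one can compute $\vp\le f$ with $J(\vp)\le\min J+\ve$ in expected time $(N+M)^{1+o(1)}L^{O(1)}$.
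\end{Theorem}

\begin{proof}
Let $\delta$ be the largest power of two with $\delta\le\ve/(64|\nu|)$. Round $f$ down to multiples of $\delta$. This raises $\min J$ by at most $\delta|\nu|$, as we see by subtracting $\delta$ from a minimizer. From now on $f$ is the rounded obstacle, $u$ is the minimizer of Lemma \ref{L:min}, and $E(\vp):=J(\vp)-J(u)$.

We start from $\vp_0=f$. Given $\vp_k\le f$ with values of $O(L)$ bits, Steps 1--3 produce $\vp_{k+1}$.

\textbf{Step 1 - Convexification.}
Extend $\vp_k$ to the vertices of $B$ by the value $\|\vp_k\|_\infty+dU^2+2$, and compute $\Gamma\vp_k$ by Theorem \ref{T:hull}. Let $\kappa$ be the largest power of two with $\kappa\le\delta/(2dn^2)$. Define $\vp$ on $Z$ by rounding
\[
\Gamma\vp_k(z)+\kappa\big(|z|^2-dn^2\big)
\]
down to a multiple of $\kappa/2$. Then $\Gamma\vp_k-\delta\le\vp\le\Gamma\vp_k$ on $Z$, and $\vp\le f$ on $X$.

For $y\in[-U,U]^d$, the maxima defining $\vp_k^*(y)$ and $\vp^*(y)$ are attained only in $X$, so the extension does not affect $J$. Convexification does not change the Legendre transform. Hence $\vp^*\le\vp_k^*+\delta$ and
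\begin{equation}\label{E:prep}
E(\vp)\le E(\vp_k)+\delta|\nu| .
\end{equation}
For $x\in X$, let $p$ be the gradient of an affine piece of $\Gamma\vp_k$ at $x$, and set $y_x=p+2\kappa x$. For $z\ne x$,
\[
\vp(z)-\vp(x)-y_x\cdot(z-x)\ge\kappa|z-x|^2-\kappa/2\ge\kappa/2 .
\]
Thus $\vp$ satisfies \eqref{E:strict}.

\textbf{Step 2 - Sparse model.}
Apply Lemma \ref{L:lump} (lumping) and Theorem \ref{T:graph} (sparse graph) to $\vp$. Round the arc lengths up to multiples of $\delta$ and divide them by $4$. Each path has only one arc of nonzero length, so the resulting distances $c$ satisfy
\begin{equation}\label{E:c}
\tfrac14D(x,y)\le c(j,x)\le D(x,y)+\tfrac34\delta\qquad\forall\,x\in X,\ \forall\,y\in Y_j .
\end{equation}
For $a:X\to\R$, the decrease in energy is
\[
G(a):=J(\vp)-J(\vp-a)=\sum_x\mu_xa(x)-\int\max_{x\in X}\big(a(x)-D(x,y)\big)\,d\nu(y).
\]
We approximate it by
\[
\widetilde G(a):=\sum_x\mu_xa(x)-\sum_j\nu_j\max_{x\in X}\big(a(x)-c(j,x)\big).
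\]
The two inequalities in \eqref{E:c} give, for every $a$,
\begin{equation}\label{E:model}
\widetilde G(a/4)\ge\tfrac14G(a),\qquad \widetilde G(a)\le G(a)+\delta|\nu| .
\end{equation}

\textbf{Step 3 - Minimum cost flow.}
We maximize $\widetilde G$ over the set
\[
\mathcal A=\{a:\ \vp-f\le a\le A\}.
\]
Delete the vertices of the graph from which $X$ cannot be reached. Add a vertex $o$, arcs $x\to o$ of length $f(x)-\vp(x)$, and arcs $o\to x$ of length $A$. Consider the linear program
\begin{equation}\label{E:LP}
\text{maximize}\quad\sum_x\mu_x\pi(x)-\sum_j\nu_j\pi(j),
\end{equation}
where $\pi(o)=0$ and $\pi(v')-\pi(v)$ is at most the length of $v\to v'$ for every arc.

For feasible $\pi$, the restriction $a=\pi|_X$ lies in $\mathcal A$ and $\pi(j)\ge\max_x(a(x)-c(j,x))$. Conversely, each $a\in\mathcal A$ has the feasible extension $\pi(v)=\max_x(a(x)-c(v,x))$, $v\ne o$, where $c$ still denotes distance in the graph without $o$. So \eqref{E:LP} maximizes $\widetilde G$ on $\mathcal A$. It is the dual of the minimum cost flow problem with supplies $\nu_j$ and demands $\mu_x$, in which $o$ balances the total. That problem is feasible for all nonnegative supplies and demands.

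All lengths are multiples of $\kappa/2$, and all elements of $\mathcal A$ have size $2^{O(L)}$. We round $\mu_x$ and $\nu_j$ to multiples of $2^{-O(L)}$, so that $\widetilde G$ changes by at most $\delta$ on $\mathcal A$. After scaling, the flow problem has integer data of $O(L)$ bits. Its dual solution yields $a\in\mathcal A$ with
\[
\widetilde G(a)\ge\max_{\mathcal A}\widetilde G-2\delta .
\]
We set $\vp_{k+1}=\vp-a$ on $X$, and note that $\vp_{k+1}\le f$.

\textbf{Step 4 - Contraction.}
The function $a^*=\vp-u$ belongs to $\mathcal A$ by Lemma \ref{L:min}, and $G(a^*)=E(\vp)$. Since $\mathcal A$ is convex and contains $0$, also $a^*/4\in\mathcal A$. From \eqref{E:model} we obtain
\[
G(a)\ge\widetilde G(a^*/4)-2\delta-\delta|\nu|\ge\tfrac14E(\vp)-3\delta|\nu| .
\]
Together with \eqref{E:prep}, this gives
\[
E(\vp_{k+1})\le\tfrac34E(\vp_k)+4\delta|\nu|,
\qquad\text{whence}\qquad
E(\vp_k)\le(\tfrac34)^kE(\vp_0)+16\delta|\nu| .
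\]
Since $E(\vp_0)\le2^{O(L)}$, we reach $E(\vp_k)\le\ve/2$ after $O(L)$ iterations.

The values of $\vp_k$ are multiples of $\kappa/2$. They satisfy $\vp_{k+1}\le f$ and $\min\vp_{k+1}\ge\min\vp_k-1-A$. So they have $O(L)$ bits throughout, as we assumed. Each iteration takes expected time $(N+M)L^{O(1)}$, plus one flow computation in a graph of that size. This proves the theorem.
\end{proof}

\subsection{Pointwise Error}
It remains to pass from the energy to the max norm. Any polynomial estimate is enough, because Theorem \ref{T:main} depends on $\ve$ only through $\log(1/\ve)$.

Let $\nu$ be of type (a). For almost every $y$, the maximum defining $\vp^*(y)$ is attained at a single node $T_\vp(y)=\nabla\vp^*(y)$. Hence $J$ is differentiable, and its partial derivatives at $u$ are $\mu_x-m_x$, where $m_x:=|\partial u(x)\cap Y|$. By convexity, $u\le f$ is a minimizer if and only if
\begin{equation}\label{E:KKT}
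\min\{f(x)-u(x),\ m_x-\mu_x\}=0\qquad\forall\,x\in X .
\end{equation}

\begin{Lemma}[stability]\label{L:stab}
Let $\nu$ be of type {\rm(a)} and let $u$ be a minimizer of \eqref{E:J}. If $\vp\le f$ and $E=J(\vp)-J(u)\le1$, then
\[
\big|\{y\in Y:T_\vp(y)\ne T_u(y)\}\big|+\osc_Y(\vp^*-u^*)\le(NU)^C\,E^{1/(2d+2)} .
\]
If $|Y|\ge1+\sum_x\mu_x$, the same bound holds for $\|\vp^*-u^*\|_{L^\infty(Y)}$.
\end{Lemma}

\begin{proof}
Let $g=\vp^*-u^*$, and let $D$ be the gap function of $\vp$. For $y\in\partial u(x)$ we have $g(y)=D(x,y)+(u-\vp)(x)$. Integration gives
\begin{equation}\label{E:id}
E=\int_YD(T_u(y),y)\,dy+\sum_x(m_x-\mu_x)(u-\vp)(x).
\end{equation}
Every term is nonnegative, by \eqref{E:KKT} and $\vp\le f$.

Let $t>0$. The set where $D(T_u(y),y)>t$ has measure at most $E/t$. If $T_u(y)=x\ne x'=T_\vp(y)$ and $D(x,y)\le t$, then
\[
0\le\vp(x)-\vp(x')-(x-x')\cdot y\le t .
\]
So $y$ lies in a slab of width at most $t$ determined by $x$ and $x'$. Summing over all pairs and optimizing in $t$, we find
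\[
|\{T_\vp\ne T_u\}|\le CN^2U^{d-1}E^{1/2}.
\]

Since $\nabla g=T_\vp-T_u$, Poincar\'e's inequality yields $\|g-\bar g\|_{L^1(Y)}\le(NU)^CE^{1/2}$, where $\bar g$ is the mean of $g$. The function $g$ is $CU$-Lipschitz. If $|g-\bar g|$ takes the value $s$, then it exceeds $s/2$ on a homothetic copy of $Y$ with ratio at least $s/(CU^2)$. Therefore $s^{d+1}\le(NU)^CE^{1/2}$, which bounds the oscillation.

Finally, if $|Y|\ge1+\sum_x\mu_x$, some node has $m_x-\mu_x\ge1/N$. By \eqref{E:id}, the mean of $g$ over $\partial u(x)\cap Y$ lies in $[0,2NE]$. This gives the last assertion.
\end{proof}

\begin{Theorem}[Monge-Amp\`ere solver]\label{T:MA}
In settings {\rm(A)} and {\rm(B)}, let $|f|\le U$ and $0\le\mu_x\le U$, with $\mu_x=0$ on $\partial\Omega_h$. Then \eqref{E:disc} has a unique solution $u_h$. For $0<\ve\le1$, one can compute $\widetilde u_h$ with
\[
\max_{x\in X}|\widetilde u_h(x)-u_h(x)|\le\ve
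\]
in expected time $N^{1+o(1)}\log^{O(1)}(U/\ve)$.
\end{Theorem}

\begin{proof}
Let $u_h$ be a solution, and let $Y=[-R,R]^d$ contain the gradients of the affine pieces of $\Gamma u_h$. We also require $R\ge U$ and $|Y|\ge1+\sum_x\mu_x$. For the solution of Lemma \ref{L:exist} (existence), an integer $R=CU^{d+2}$ suffices.

At an interior node we have $\partial u_h(x)\subset Y$, so $m_x=|\partial u_h(x)|$. At a boundary node we have $m_x\ge0=\mu_x$, with equality if $u_h(x)<f(x)$. Thus $u_h$ satisfies \eqref{E:KKT} and minimizes \eqref{E:J}. Every node has a subgradient in $Y$, so
\begin{equation}\label{E:back}
u_h(x)=\max_{y\in Y}\big(x\cdot y-u_h^*(y)\big)\qquad\forall\,x\in X .
\end{equation}
Given two solutions, take $R$ large enough for both. Lemma \ref{L:stab} (stability) with $E=0$, together with \eqref{E:back}, shows that they coincide.

Now apply Theorem \ref{T:main} with $R$ in place of $U$ and with tolerance $(\ve/(NU))^C$. By Lemma \ref{L:stab}, its output satisfies $|\vp^*-u_h^*|\le\ve$ on $Y$. In view of \eqref{E:back}, the function
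\[
\widetilde u_h(x):=\max_{y\in Y}\big(x\cdot y-\vp^*(y)\big)
\]
has the required accuracy. Extend $\vp$ to $Z$ as in Step 1 of the proof of Theorem \ref{T:main}, which does not change $\vp^*$ on $Y$. Each value $\widetilde u_h(x)$ is then a linear program in $d+1$ variables, with the separation oracle of Lemma \ref{L:query}. It is solved in time $\log^{O(1)}(NU/\ve)$.
\end{proof}

\section{Optimal Transport}\label{S:OT}

Suppose now that $\sum_x\mu_x=|\nu|$. Then $J$ is invariant under the addition of constants. The obstacle plays no role, and we take $f=0$. The nodes are again as in setting (A) or (B).

\subsection{Semi-Discrete and Discrete Problems}

\begin{Corollary}[semi-discrete transport]\label{C:semi}
Let $\nu$ be of type {\rm(a)}, and let $T$ be the optimal map from $\nu$ to $\sum_x\mu_x\delta_x$ for the quadratic cost. For $0<\ve\le1$, in expected time $N^{1+o(1)}\log^{O(1)}(U/\ve)$ one can compute $\vp$ such that $T_\vp=T$ on $Y$ outside a set of measure at most $\ve$.
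\end{Corollary}

\begin{proof}
A minimizer $u$ has $m_x\ge\mu_x$ by \eqref{E:KKT}. The totals agree, so $m_x=\mu_x$. Hence $T_u=\nabla u^*$ is the optimal map \cite{AHA}. Apply Theorem \ref{T:main} with tolerance $(\ve/(NU))^C$, and then Lemma \ref{L:stab}.
\end{proof}

\begin{Corollary}[exact discrete transport]\label{C:exact}
Let $\nu$ be of type {\rm(b)} and let the masses $\mu_x$ be integers. An optimal plan for the cost $|x-y|^2$ can be computed exactly in expected time $(N+M)^{1+o(1)}\log^{O(1)}U$.
\end{Corollary}

\begin{proof}
A plan $\gamma$ is optimal if it maximizes $\Phi(\gamma)=\sum\gamma(x,y)\,x\cdot y$. By linear programming duality, $\max\Phi=\min J$. This value is an integer, because some optimal plan is integral. For every plan $\gamma$ and every $\vp$,
\begin{equation}\label{E:gap}
\sum\gamma(x,y)D(x,y)=J(\vp)-\Phi(\gamma).
\end{equation}

Run the solver with $\ve=1/32$, and perform Steps 1 and 2 once more. This gives $\vp$ with $E(\vp)\le1/16$ and a graph satisfying \eqref{E:c}. In this graph, without the vertex $o$, compute an integral minimum cost flow from $\nu$ to $\mu$. Route an optimal plan along shortest paths and use \eqref{E:c} and \eqref{E:gap}. This shows that the minimum cost is at most $E(\vp)+\delta|\nu|<1/4$.

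Decompose the flow into paths. There are at most as many paths as arcs, and each has $O(L)$ arcs, so this is within the time bound. The endpoints of the paths define an integral plan $\gamma$, and \eqref{E:c} gives $\sum\gamma D<1$. By \eqref{E:gap},
\[
\Phi(\gamma)>J(\vp)-1\ge\max\Phi-1 .
\]
Since $\Phi(\gamma)$ and $\max\Phi$ are integers, $\gamma$ is optimal.
\end{proof}

In particular, take two sets of $N$ points in the plane with integer coordinates of polynomial size. A perfect matching between them that minimizes the sum of squared distances is found in expected time $N^{1+o(1)}$.

\subsection{Comparison with Other Methods}
For convex envelopes on a cube, Corollary \ref{C:rate} gives the orders $h$ and $h^2$ for $f\in C^{0,1}$ and $f\in C^{1,1}$, at a total cost of $O(N\log N)$. The corresponding orders in \cite{LN} are $h^{1/3}$ and $h$, and they require the same regularity of $u$. On the other hand, the two-scale method applies to unstructured meshes and curved boundaries in every dimension. For $d\ge3$ our nodes, including those on the boundary, must lie on a grid.

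Theorem \ref{T:MA} concerns the Oliker--Prussner scheme and leaves its discretization error unchanged. It does not bound the number of Howard or Newton iterations for any scheme. In Corollary \ref{C:semi} the continuous measure is uniform on a box, whereas in Corollary \ref{C:exact} both sets of weights are arbitrary.

The factor $N^{o(1)}$ comes only from the flow algorithm. All other steps take $N$ times a power of $L$. That power is large and grows with $d$, so the results of Sections \ref{S:cost} and \ref{S:OT} are statements about asymptotic complexity. We have not implemented the algorithms.

\begin{thebibliography}{99}

\bibitem{AM} A. Abdelkader and D. M. Mount, \emph{Economical Delone sets for approximating convex bodies}, Proc. SWAT, 2018.

\bibitem{ARSY} P. K. Agarwal, S. Raghvendra, P. Shirzadian, and K. Yao, \emph{Fast and accurate approximations of the optimal transport in semi-discrete and discrete settings}, Proc. SODA, 2024.

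\bibitem{AFM} S. Arya, G. D. da Fonseca, and D. M. Mount, \emph{Near-optimal $\ve$-kernel construction and related problems}, Proc. SoCG, 2017.

\bibitem{AHA} F. Aurenhammer, F. Hoffmann, and B. Aronov, \emph{Minkowski-type theorems and least-squares clustering}, Algorithmica \textbf{20} (1998).

\bibitem{ABGV} G. Auricchio, F. Bassetti, S. Gualandi, and M. Veneroni, \emph{Computing Kantorovich--Wasserstein distances on $d$-dimensional histograms using $(d+1)$-partite graphs}, Proc. NeurIPS, 2018.

\bibitem{AK} B. Awerbuch and R. Kleinberg, \emph{Online linear optimization and adaptive routing}, J. Comput. System Sci. \textbf{74} (2008).

\bibitem{Bar} A. Barvinok, \emph{A course in convexity}, American Mathematical Society, 2002.

\bibitem{BNW} A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen, \emph{Negative-weight single-source shortest paths in near-linear time}, Proc. FOCS, 2022.

\bibitem{vdB} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, and A. Sidford, \emph{A deterministic almost-linear time algorithm for minimum-cost flow}, Proc. FOCS, 2023.

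\bibitem{Chan} T. M. Chan, \emph{Output-sensitive results on convex hulls, extreme points, and related problems}, Discrete Comput. Geom. \textbf{16} (1996).

\bibitem{Chaz} B. Chazelle, \emph{An optimal convex hull algorithm in any fixed dimension}, Discrete Comput. Geom. \textbf{10} (1993).

\bibitem{CKL} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva, \emph{Maximum flow and minimum-cost flow in almost-linear time}, Proc. FOCS, 2022.

\bibitem{CS} K. L. Clarkson and P. W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. \textbf{4} (1989).

\bibitem{Ed} H. Edelsbrunner, \emph{Algorithms in combinatorial geometry}, Springer, 1987.

\bibitem{EM} H. Edelsbrunner and E. P. M\"ucke, \emph{Simulation of simplicity: a technique to cope with degenerate cases in geometric algorithms}, ACM Trans. Graph. \textbf{9} (1990).

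\bibitem{GT} H. N. Gabow and R. E. Tarjan, \emph{Faster scaling algorithms for network problems}, SIAM J. Comput. \textbf{18} (1989).

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver, \emph{Geometric algorithms and combinatorial optimization}, Springer, 1988.

\bibitem{Gr} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960).

\bibitem{KMT} J. Kitagawa, Q. M\'erigot, and B. Thibert, \emph{Convergence of a Newton algorithm for semi-discrete optimal transport}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{LR} N. Lahn and S. Raghvendra, \emph{An $\widetilde O(n^{5/4})$ time $\ve$-approximation algorithm for RMS matching in a plane}, Proc. SODA, 2021.

\bibitem{Le} H. W. Lenstra, Jr., \emph{Integer programming with a fixed number of variables}, Math. Oper. Res. \textbf{8} (1983).

\bibitem{LN} W. Li and R. H. Nochetto, \emph{Two-scale methods for convex envelopes}, arXiv:1812.11519.

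\bibitem{Lu} Y. Lucet, \emph{Faster than the fast Legendre transform, the linear-time Legendre transform}, Numer. Algorithms \textbf{16} (1997).

\bibitem{Me} Q. M\'erigot, \emph{A multiscale approach to optimal transport}, Comput. Graph. Forum \textbf{30} (2011).

\bibitem{NNZ} R. H. Nochetto, D. Ntogkas, and W. Zhang, \emph{Two-scale method for the Monge-Amp\`ere equation: convergence to the viscosity solution}, Math. Comp. \textbf{88} (2019).

\bibitem{NZ} R. H. Nochetto and W. Zhang, \emph{Pointwise rates of convergence for the Oliker--Prussner method for the Monge-Amp\`ere equation}, Numer. Math. \textbf{141} (2019).

\bibitem{Ob1} A. M. Oberman, \emph{The convex envelope is the solution of a nonlinear obstacle problem}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem{Ob2} A. M. Oberman, \emph{Computing the convex envelope using a nonlinear partial differential equation}, Math. Models Methods Appl. Sci. \textbf{18} (2008).

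\bibitem{OP} V. I. Oliker and L. D. Prussner, \emph{On the numerical solution of the equation $z_{xx}z_{yy}-z_{xy}^2=f$ and its discretizations, I}, Numer. Math. \textbf{54} (1988).

\bibitem{Sch} B. Schmitzer, \emph{A sparse multiscale algorithm for dense optimal transport}, J. Math. Imaging Vision \textbf{56} (2016).

\bibitem{SA} R. Sharathkumar and P. K. Agarwal, \emph{Algorithms for the transportation problem in geometric settings}, Proc. SODA, 2012.

\bibitem{VW} C. Vernicos and C. Walsh, \emph{Flag-approximability of convex bodies and volume growth of Hilbert geometries}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem{Zu} G. Zuzic, \emph{A simple boosting framework for transshipment}, Proc. ESA, 2023.

\end{thebibliography}

\end{document}
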